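\documentclass[10pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm,esint,mathrsfs}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Hn}{\mathcal{H}^{n-1}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\F}{\mathscr{F}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title{A characterization of free boundaries\\ for cavity problems in measurable media}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine which sets occur as positivity sets of minimizers of the Alt--Caffarelli functional with bounded, measurable, uniformly elliptic coefficients. In $\R^n$, and locally near any free boundary point, they are exactly the open sets with an $(n-1)$-Ahlfors regular boundary, exterior corkscrew balls and interior John curves. In particular, the free boundary is rectifiable and has locally finite $\Hn$ measure, so the dimension bound $n-\varsigma$ of dos Prazeres and Teixeira holds with the optimal value $\varsigma=1$. Conversely, every such set is realized in an isotropic medium, and the flux density across its boundary can be any function bounded away from zero and infinity.
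\end{abstract}

\section{Introduction}

Let $\Omega\subset\R^n$, $n\ge2$, be open, and let $A=(a_{ij}(x))$ be a symmetric measurable matrix with
\begin{equation}\label{ellip}
\lambda I\le A(x)\le\Lambda I,\qquad 0<\lambda\le\Lambda<\infty .
\end{equation}
This paper concerns the functional
\begin{equation}\label{AC}
\F(u,B)=\int_B\Big\{\frac12\langle A\nabla u,\nabla u\rangle+\chi_{\{u>0\}}\Big\}\,dx .
\end{equation}
A \emph{minimizer in $\Omega$} is a nonnegative $u\in H^1_{\rm loc}(\Omega)$ such that $\F(u,B)\le\F(u+\phi,B)$ for all balls $B\Subset\Omega$ and all $\phi\in H^1_0(B)$. Its free boundary is $\partial\{u>0\}\cap\Omega$.

The functional \eqref{AC} is the standard variational model for jets and cavities. For $A=I$, Alt and Caffarelli \cite{AC} proved that minimizers are Lipschitz and that the free boundary is Ahlfors regular and smooth outside an $\Hn$-null set. The positivity set is also nontangentially accessible, see \cite{ACS,DET}. Measure estimates for the free boundary have been extended to almost minimizers \cite{DET} and to periodic media \cite{Fe}. These results start from a Lipschitz estimate, which under \eqref{ellip} alone fails even for solutions of $\dv(A\nabla h)=0$.

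For measurable $A$, dos Prazeres and Teixeira \cite[Theorem 1.1]{PT} showed that minimizers nevertheless grow linearly from the free boundary. They deduced that $\{u>0\}$ has positive density and that the free boundary has dimension at most $n-\varsigma$, for some universal $\varsigma\in(0,1]$. They obtained $\varsigma=1$ when the homogeneous equation has Lipschitz estimates, and suggested that no such improvement should be expected in general. Snelson and Teixeira later carried the growth estimates to other rough problems \cite{ST1,ST2}. We know of no later improvement of the dimension bound for general measurable $A$.

We show that $\varsigma=1$ in every medium, and we find all the geometric restrictions that minimality imposes. For an open set $D\subset\Omega$ write
\[
\Gamma=\partial D\cap\Omega,\qquad d(x)=\dist(x,\R^n\setminus D).
\]

\begin{definition}\label{adm}
Let $K\ge1$. The set $D$ is \emph{$K$-admissible in $\Omega$} if the following hold whenever $\xi\in\Gamma$ and $B_{Kr}(\xi)\subset\Omega$.
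\begin{enumerate}
\item[(a)] $K^{-1}r^{n-1}\le\Hn(\Gamma\cap B_r(\xi))\le Kr^{n-1}$.
\item[(b)] $B_r(\xi)\setminus D$ contains a ball of radius $r/K$.
\item[(c)] Each $x\in D\cap B_r(\xi)$ is the initial point of a $1$-Lipschitz curve $\gamma\colon[0,r]\to D$ with $d(\gamma(s))\ge s/K$ for all $s$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{direct}
There is $K=K(n,\lambda,\Lambda)$ such that, for every minimizer $u$ in $\Omega$, the set $D=\{u>0\}$ is $K$-admissible in $\Omega$, and
\[
\dv(A\nabla u)=q\,\Hn|_\Gamma\quad\text{with}\quad K^{-1}\le q\le K .
\]
Moreover, $K^{-1}r\le\sup_{B_r(\xi)}u\le Kr$ for $\xi$ and $r$ as in Definition \ref{adm}. The free boundary is countably $(n-1)$-rectifiable, and $\Hn$-almost all of it belongs to the reduced boundary of $D$.
\end{theorem}

When $\Omega=\R^n$, the free boundary is therefore uniformly rectifiable, since this holds for any Ahlfors regular boundary with corkscrew balls on both sides \cite{DJ}. Our main result is the converse of Theorem \ref{direct}.

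\begin{theorem}\label{converse}
Let $D$ be $K$-admissible in $\Omega$, let $\xi_0\in\Gamma$, and let $q\colon\Gamma\to[K^{-1},K]$ be a Borel function. There are an open neighborhood $U\subset\Omega$ of $\xi_0$, a measurable scalar function $a$ with $C^{-1}\le a\le C$, $C=C(n,K)$, and a minimizer $u$ in $U$ for the medium $A=aI$, such that
\[
\{u>0\}=D\cap U,\qquad \dv(a\nabla u)=q\,\Hn|_\Gamma\quad\text{in }U .
\]
In every ball $B\Subset U$, $u$ is the only minimizer with its boundary values. If $\Omega=\R^n$, one can take $U=\R^n$.
\end{theorem}

Thus, for a nonempty open set $D\ne\R^n$, the following are equivalent, with quantitative dependence of the constants:
\begin{enumerate}
\item[(i)] $D$ is $K$-admissible in $\R^n$ for some $K$;
\item[(ii)] $D$ is the positivity set of a minimizer in $\R^n$ for some medium satisfying \eqref{ellip};
\item[(iii)] the same holds for some isotropic medium.
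\end{enumerate}
The ellipticity ratio in Theorem \ref{converse} depends on $K$. We do not describe the sets that occur for a fixed ratio.

Three admissible sets illustrate the difference from the classical theory. The epigraph of any Lipschitz function is admissible, so a free boundary may be nowhere $C^1$. The set $\{x_1x_2>0\}$ is admissible, so two components of $\{u>0\}$ may touch, and the Harnack chain condition can fail. Finally, the complement of $\{0\}\cup\bigcup_{k\in\mathbb Z}\overline B_{2^{k-3}}(2^ke_1)$ is admissible, so all components of the zero set may be bounded.

The proof of Theorem \ref{direct} follows the scheme of \cite{AC}, with energy estimates in place of gradient bounds. Most of the paper is devoted to Theorem \ref{converse}. We first solve the \emph{linear} equation $-\dv(d^2\nabla v)=q\Hn|_\Gamma$ and prove that $v$ is comparable to $1/d$. Then $1/v$ is comparable to $d$ and solves an equation with the uniformly elliptic coefficient $(dv)^2$. A flow that compresses $D$ and fixes its complement turns this solution into a minimizer. Homogenization then restores isotropy.

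Theorems \ref{direct} and \ref{converse} are analogous to the characterization of quasiminimal surfaces by David and Semmes \cite{DS}. Scalar coefficients whose Green function is comparable to the distance were constructed for planar Cantor sets, by a different method, by David and Mayboroda \cite{DM}. They also point out that a monotone function of a solution solves another scalar equation. Negative powers of potentials of a boundary measure appear in \cite{DEM}, and equations weighted by the distance are studied in \cite{DFM}. Other borrowed ideas are credited where they are used.

\section{Preliminaries}

We use the De Giorgi--Nash--Moser theory freely, see \cite[Chapter 8]{GT}. We write $f\approx g$ if $cg\le f\le Cg$, and $\E_A(\phi;U)=\int_U\langle A\nabla\phi,\nabla\phi\rangle$, omitting $U$ when it contains the support of $\phi$. The space $H^1_c(U)$ consists of the $H^1$ functions with compact support in $U$.

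We quote two groups of results. The first is in \cite[Section 3.5]{AFP}.

\begin{theorem}[De Giorgi, Federer]\label{federer}
A set whose boundary has locally finite $\Hn$ measure has locally finite perimeter. If $E$ has locally finite perimeter, its reduced boundary $\partial^*E$ is countably $(n-1)$-rectifiable and its perimeter measure is $\Hn|_{\partial^*E}$. The set $E$ has density $1/2$ on $\partial^*E$, and density $0$ or $1$ at $\Hn$-almost every other point.
\end{theorem}

Matrices $A^k$ satisfying \eqref{ellip} with common constants \emph{$G$-converge} to $A$ in a bounded open set $U$ if, for each $f\in H^{-1}(U)$, the $H^1_0(U)$ solutions of $\dv(A^k\nabla w)=f$ converge weakly to the solution for $A$. Part (i) below is due to Marino and Spagnolo \cite{MS}. The other parts are standard, see \cite{Da,JKO}.

\begin{theorem}[$G$-convergence]\label{Gconv}
\begin{enumerate}
\item[(i)] On a cube, every $A$ satisfying \eqref{ellip} is the $G$-limit of scalar matrices $b_kI$ with $c\le b_k\le C$, where $c,C>0$ depend only on $n,\lambda,\Lambda$.
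\item[(ii)] $G$-convergence on a cube is preserved if all the matrices are multiplied by the same positive function, continuous on the closed cube. It is also preserved if they are all extended to a larger set by the same elliptic matrix.
\item[(iii)] If $A^k$ $G$-converges to $A$ in $U$ and $w_k\rightharpoonup w$ in $H^1(U)$, then $\E_A(w;U)\le\liminf\E_{A^k}(w_k;U)$. If also $\dv(A^k\nabla w_k)=0$, then $\dv(A\nabla w)=0$.
\end{enumerate}
\end{theorem}

Until the end of Section \ref{sec-direct}, $u$ is a minimizer in $\Omega$, $D=\{u>0\}$, and constants depend only on $n,\lambda,\Lambda$. Comparison with $u-t\phi$, for $\phi\ge0$ and $t\downarrow0$, shows that
\[
\mu:=\dv(A\nabla u)
\]
is a nonnegative Radon measure. For a ball $B\Subset\Omega$ of radius $r$, let $h_B$ solve $\dv(A\nabla h_B)=0$ with $h_B-u\in H^1_0(B)$. Then $h_B\ge u$. Poincar\'e's inequality and minimality give
\begin{equation}\label{repl}
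\frac{c}{r^2}\int_B(h_B-u)^2\le\E_A(h_B-u;B)=\E_A(u;B)-\E_A(h_B;B)\le2|B\setminus D| .
\end{equation}

The next estimates are essentially those of \cite{PT}. We give a short proof in which the constants do not depend on $u$.

\begin{theorem}[Linear growth]\label{growth}
The minimizer $u$ is continuous, and $\mu$ is supported on $\Gamma$. Moreover:
\begin{enumerate}
\item[(i)] if $u(\xi)=0$ and $B_{2r}(\xi)\Subset\Omega$, then $\sup_{B_r(\xi)}u\le Cr$;
\item[(ii)] if $x\in D$ and $B_{6d(x)}(x)\subset\Omega$, then $u(x)\approx d(x)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $B^0=B_{2r}(\xi)\Subset\Omega$ be any ball, and let $y\in B_r(\xi)$ be a Lebesgue point of $u$. Put $B^k=B_{2^{1-k}r}(y)$ for $k\ge1$, and $h_k=h_{B^k}$. By comparison, $u\le h_{k+1}\le h_k$ in $B^{k+1}$. Local boundedness of solutions and \eqref{repl} yield
\[
(h_k-h_{k+1})(y)\le C\fint_{B^{k+1}}(h_k-u)\le C2^{-k}r,
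\qquad
|h_k(y)-u(y)|\le C\fint_{B^k}|h_k-u(y)|\to0 .
\]
Summing in $k$, we get $0\le h_0-u\le Cr$ almost everywhere in $B_r(\xi)$. Since $h_0$ is continuous and $r$ can be arbitrarily small, $u$ has a continuous representative. So $D$ is open, and $u$ solves the homogeneous equation in $D$. If $u(\xi)=0$, Harnack's inequality gives $u\le h_0\le Ch_0(\xi)\le Cr$ in $B_r(\xi)$. This proves (i) and the upper bound in (ii).

For the lower bound let $\ell=d(x)$. Take a cutoff $\eta\in C_c^\infty(B_{\ell/2}(x))$ with $\eta=1$ on $B_{\ell/4}(x)$ and $|\nabla\eta|\le C/\ell$. Comparing $u$ with $(1-\eta)u$ and using the inequalities of Caccioppoli and Harnack, we find
\[
|B_{\ell/4}|\le\tfrac12\E_A\big((1-\eta)u;B_{\ell/2}(x)\big)\le C\ell^{n-2}u(x)^2 .\qedhere
\]
\end{proof}

\section{Geometry of the free boundary}\label{sec-direct}

In this section we prove Theorem \ref{direct}. The curves in (c) come from Caffarelli's polygonal argument, which is also invoked in \cite{PT}. Its basic step is the following.

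\begin{lemma}\label{step}
There is $\tau>0$ with this property. If $x\in D$ and $B_{6d(x)}(x)\subset\Omega$, then some $x'$ satisfies $|x'-x|\le(1-\tau)d(x)$ and $u(x')\ge(1+\tau)u(x)$.
\end{lemma}

\begin{proof}
Let $\xi\in\Gamma$ be nearest to $x$, and let $z\in[x,\xi]$ satisfy $|z-\xi|=2td(x)$. By Theorem \ref{growth}, $u(z)\le u(x)/2$ for a small universal $t$. Let $m$ be the maximum of $u$ on $\overline B_{(1-t)d(x)}(x)$. Harnack's inequality for $m-u$ gives
\[
u(x)/2\le m-u(z)\le C_t\,(m-u(x)).
\]
Take $\tau=\min\{t,1/(2C_t)\}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{direct}]
Let $\xi\in\Gamma$ and $B_{20r}(\xi)\subset\Omega$. Balls in this proof are centered at $\xi$ unless another center is shown.

Given $x_0\in D\cap B_r$, apply Lemma \ref{step} repeatedly to obtain a polygon $x_0,x_1,\dots$. This is possible as long as its length is at most $r$, because its last vertex then lies in $B_{2r}$. The length eventually exceeds $r$, since $u(x_k)$ grows geometrically and $u$ is bounded in $B_{2r}$. Let $\gamma$ parametrize the polygon by arclength. If $s\le r$ and $\gamma(s)$ lies on the side $[x_k,x_{k+1}]$, then
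\[
s\le\sum_{j\le k}d(x_j)\le C\sum_{j\le k}u(x_j)\le Cu(x_k)\le Cd(x_k)\le\frac C\tau\, d(\gamma(s)).
\]
This proves (c). Taking $x_0\in B_{r/4}$ and $s=r/4$, we also get $\sup_{B_{r/2}}u\ge cr$.

Let $h=h_{B_r}$. By Harnack's inequality, $h\ge cr$ in $B_{r/2}$. On the other hand $u\le Ctr$ in $B_{tr}$. Fixing $t$ small gives $\int_{B_r}(h-u)^2\ge cr^{n+2}$, so by \eqref{repl}
\begin{equation}\label{density}
cr^n\le\E_A(h-u;B_r)\le2|B_r\setminus D| .
\end{equation}
By the maximum principle, $0\le h-u\le Cr$. Approximate $h-u$ in $H^1_0(B_r)$ by test functions with values in $[0,Cr]$. This gives
\[
\E_A(h-u;B_r)=-\int_{B_r}\langle A\nabla u,\nabla(h-u)\rangle\le Cr\,\mu(B_r).
\]
In the other direction, a cutoff function and Caccioppoli's inequality give $\mu(B_r)\le Cr^{-1}\int_{B_{2r}}|\nabla u|\le Cr^{n-1}$. Hence
\begin{equation}\label{AR}
\mu(B_r(\xi))\approx r^{n-1}\qquad\text{if }\xi\in\Gamma,\ B_{20r}(\xi)\subset\Omega .
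\end{equation}
By the density theorem \cite[Theorem 2.56]{AFP}, $\mu\approx\Hn|_\Gamma$. This proves (a) and the formula for $\dv(A\nabla u)$.

Now suppose $B_{100r}\subset\Omega$ and $0<\epsilon<1/2$. By \eqref{AR}, an $\epsilon r$-separated subset of $\Gamma\cap B_r$ has at most $C\epsilon^{1-n}$ points. So the points of $B_{r/2}$ within distance $\epsilon r$ of $\Gamma$ form a set of measure at most $C\epsilon r^n$. For a small universal $\epsilon$, estimate \eqref{density} at radius $r/2$ gives $y\in B_{r/2}\setminus D$ such that $B_{\epsilon r}(y)$ misses $\Gamma$. This ball lies in $B_r\setminus D$, which proves (b).

By (b) and (c), $D$ has density neither $0$ nor $1$ at any point of $\Gamma$. The remaining assertions follow from Theorem \ref{federer}.
\end{proof}

\section{Potentials weighted by the distance}\label{sec-pot}

We turn to the converse. From now on, $D\subset\R^n$ is open, $\emptyset\ne D\ne\R^n$, $\mu$ is a nonnegative Radon measure on $\partial D$, and $\cO\subset\R^n$ is open. We assume the following for some $K\ge1$.
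\begin{enumerate}
\item[(J)] Each $x\in D$ is the initial point of a $1$-Lipschitz curve $\gamma\colon[0,\infty)\to D$ with $d(\gamma(s))\ge s/K$.
\item[(M)] For all $x\in\R^n$ and $r,\epsilon>0$, we have $\mu(B_r(x))\le Kr^{n-1}$ and $|B_r(x)\cap\{0<d<\epsilon\}|\le K\epsilon r^{n-1}$.
\item[(E)] If $x\in D\cap\cO$, $\xi\in\partial D$ and $B_r(\xi)\subset B_{4d(x)}(x)$, then $\mu(B_r(\xi))\ge r^{n-1}/K$, and $B_r(\xi)\setminus D$ contains a ball of radius $r/K$.
\end{enumerate}
Constants now depend only on $n$ and $K$. Theorem \ref{converse} is reduced to this setting at the end of Section \ref{sec-iso}. In the global case, $\cO=\R^n$.

\begin{theorem}\label{potential}
There is a nonnegative $v\in C^1(D)$ such that the field $F=-\chi_Dd^2\nabla v$ satisfies $\dv F=\mu$ in $\R^n$, and
\[
|F|\le C\ \text{ in }\R^n,\qquad v\le C/d\ \text{ in }D,\qquad v\ge c/d\ \text{ in }D\cap\cO .
\]
\end{theorem}

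To pass from equations in $D$ to equations in $\R^n$, we use the cutoffs $\eta_t=\min\{1,(d/t-1)^+\}$. They satisfy $d|\nabla\eta_t|\le2$, and on each compact subset of $D$ they equal $1$ for small $t$. By dominated convergence,
\begin{equation}\label{cutoff}
\lim_{t\to0}\int_D|h|\,|\nabla\eta_t|=0\qquad\text{whenever }h/d\in L^1(D).
\end{equation}

The proof of Theorem \ref{potential} needs three lemmas. The first transports mass along John curves, as in the solution of the divergence equation in \cite{ADM}.

\begin{lemma}\label{field}
There is a vector field $X$ on $\R^n$, smooth in $D$ and with Lipschitz constant at most $C$, such that $|X|\le Cd$ in $\R^n$ and $\dv X\ge1$ in $D$.
\end{lemma}

\begin{proof}
Fix $0\le\theta\in C_c^\infty(B_1)$ with $\theta=1$ on $B_{1/2}$. Given $y\in D$, take its curve $\gamma$ from (J), and put $\rho(s)=(d(y)+s)/(6K)$. Since $d(\gamma(s))\ge\max\{s/K,d(y)-s\}$, we have
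\[
2\rho(s)\le d(\gamma(s))\le6K\rho(s).
\]
Define
\[
\theta_s(x)=\rho(s)^{-n}\theta\Big(\frac{x-\gamma(s)}{\rho(s)}\Big),\quad
b_s(x)=\gamma'(s)+\rho'(s)\frac{x-\gamma(s)}{\rho(s)},\quad
Y_y=\int_0^\infty\theta_sb_s\,ds .
\]
On the support of $\theta_s$ we have $d(x)\approx\rho(s)$, and hence $s+d(y)+|x-y|\le Cd(x)$. Therefore $Y_y$ is smooth, $|\nabla^kY_y|\le C_kd^{1-n-k}$ for $k\ge0$, and $Y_y(x)=0$ unless $d(y)+|x-y|\le Cd(x)$. Also $\partial_s\theta_s=-\dv(\theta_sb_s)$, so $\dv Y_y=\theta_0$.

Choose a maximal family of points $y_i\in D$ such that the balls $B_{\rho_i/10}(y_i)$, with $\rho_i=d(y_i)/(6K)$, are disjoint. Then the balls $B_{\rho_i/2}(y_i)$ cover $D$. Set $X=\sum_i\rho_i^nY_{y_i}$ in $D$. For the indices that contribute in $B_{d(x)/2}(x)$, the disjoint balls lie in $B_{Cd(x)}(x)$, so $\sum\rho_i^n\le Cd(x)^n$. Thus the series converges in $C^\infty_{\rm loc}(D)$, and $|X|\le Cd$, $|\nabla X|\le C$. Moreover,
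\[
\dv X=\sum_i\theta\big((x-y_i)/\rho_i\big)\ge1 .
\]
Extend $X$ by zero outside $D$.
\end{proof}

\begin{lemma}\label{sobolev}
Let $dm=d(x)^2dx$. For $\phi\in H^1_c(D)$,
\begin{equation}\label{HS}
\int\phi^2\,dx+\Big(\int|\phi|^{2+4/n}\,dm\Big)^{n/(n+2)}\le C\int|\nabla\phi|^2\,dm .
\end{equation}
\end{lemma}

\begin{proof}
Let $N=\|d\nabla\phi\|_2$. By Lemma \ref{field},
\[
\|\phi\|_2^2\le\int\phi^2\dv X=-2\int\phi\,X\cdot\nabla\phi\le C\|\phi\|_2N .
\]
So $\|\phi\|_2\le CN$, and also $\|\nabla(d\phi)\|_2\le CN$. If $n\ge3$, the inequalities of H\"older and Sobolev give
\[
\int|\phi|^{2+4/n}\,dm\le\|d\phi\|_{2n/(n-2)}^2\|\phi\|_2^{4/n}\le CN^{2+4/n}.
\]
If $n=2$, then $\int\phi^4\,dm\le C\|\nabla(d\phi^2)\|_1^2\le C(\|\phi\|_2^2+\|\phi\|_2N)^2\le CN^4$.
\end{proof}

For an open set $U\Subset D$ and a bounded $f\ge0$, let $G_Uf\in H^1_0(U)$ be the solution of $-\dv(d^2\nabla V)=f$ in $U$, extended by zero. It is nonnegative, bounded, and continuous in $U$.

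\begin{lemma}\label{green}
If $x\in U$ and $f=0$ in $B_R(x)$, then $G_Uf(x)\le CR^{-n}\int f$.
\end{lemma}

\begin{proof}
Let $V=G_Uf$ and $M=\int_Uf$. We may assume $M>0$. For $k>0$, testing with $\min\{V,k\}$ gives $\int|\nabla\min\{V,k\}|^2dm\le kM$. By \eqref{HS},
\begin{equation}\label{weak}
m(\{V>k\})\le C(M/k)^{(n+2)/n}.
\end{equation}
Let $z=(V-k)^+$, $\eta\in C_c^\infty(B_R(x))$ and $p\ge1$. Testing with $\eta^2z^{2p-1}$ gives
\[
\int|\nabla(\eta z^p)|^2\,dm\le Cp^2\int|\nabla\eta|^2z^{2p}\,dm .
\]
Combine this with \eqref{HS} for $p=((n+2)/n)^j$, $j\ge0$. Moser's iteration yields
\[
\sup_{B_s(x)}z\le C(t-s)^{-(n+2)/2}\Big(\int_{B_t(x)}z^2\,dm\Big)^{1/2},\qquad 0<s<t\le R .
\]
Write $\omega(s)=\sup_{B_s(x)}V$. By \eqref{weak},
\[
\omega(s)\le k+C(t-s)^{-(n+2)/2}(M/k)^{(n+2)/(2n)}\,\omega(t).
\]
Take $k=C_1M(t-s)^{-n}$ with $C_1$ so large that the coefficient of $\omega(t)$ is at most $2^{-n-1}$. Iterating over the radii $(1-2^{-j-1})R$, and using that $\omega$ is bounded, we get $\omega(R/2)\le CMR^{-n}$.
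\end{proof}

\begin{proof}[Proof of Theorem \ref{potential}]
\emph{Step 1: moving the source into $D$.} For $\epsilon>0$, take a maximal $\epsilon$-separated set $\{\xi_i\}\subset\partial D$ and a Borel partition of $\partial D$ into sets $\Delta_i\subset B_\epsilon(\xi_i)$. By (J) there are points $y_i$ with $|y_i-\xi_i|\le2\epsilon$ and $d(y_i)\ge\epsilon/K$. Put
\[
f_\epsilon=\sum_i\frac{\mu(\Delta_i)}{|B^i|}\chi_{B^i},\qquad B^i=B_{\epsilon/(2K)}(y_i).
\]
Then $f_\epsilon\to\mu$ in distributions. The balls $B^i$ have bounded overlap and lie in $\{\epsilon/(2K)\le d\le3\epsilon\}$. So (M) gives $f_\epsilon\le C/(d+\epsilon)$ and $\int_{B_r(x)}f_\epsilon\le Cr^{n-1}$ for every ball.

\emph{Step 2: the upper bound.} We claim that
\begin{equation}\label{upper}
G_Uf_\epsilon\le C/(d+\epsilon)\quad\text{for every }U\Subset D .
\end{equation}
Fix $x\in U$ and let $R=(d(x)+\epsilon)/2$. Let $f^0$ be the restriction of $f_\epsilon$ to $B_R(x)$, and for $j\ge1$ let $f^j$ be its restriction to $B_{2^jR}(x)\setminus B_{2^{j-1}R}(x)$. Lemma \ref{green} gives
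\[
\sum_{j\ge1}G_Uf^j(x)\le C\sum_{j\ge1}(2^jR)^{-1}\le C/R .
\]
If $d(x)\ge7\epsilon$, then $f^0=0$ and we are done. Otherwise $R\le4\epsilon$. Let $V=G_Uf^0$. By \eqref{HS}, $\|V\|_2^2\le C\int f^0V$, so $\|V\|_2\le C\|f^0\|_2\le C\epsilon^{n/2-1}$. We have $-\dv(d^2\nabla V)\le f^0$ in $D$, and $d\approx\epsilon$ within distance $\epsilon/(4K)$ of the support of $f^0$. On that support, local boundedness of subsolutions gives
\[
V\le C\big(\epsilon^{-n/2}\|V\|_2+\|f^0\|_\infty\big)\le C_2/\epsilon .
\]
Testing with $(V-C_2/\epsilon)^+$ extends this bound to $U$. This proves \eqref{upper}.

\emph{Step 3: passing to the limit.} After rescaling, the coefficient $d^2$ is uniformly elliptic and uniformly Lipschitz on the balls $B_{d(x)/2}(x)$. So interior $C^{1,\alpha}$ estimates apply. Letting $U$ exhaust $D$, we obtain $V_\epsilon\ge0$ with
\[
-\dv(d^2\nabla V_\epsilon)=f_\epsilon\ \text{ in }D,\qquad V_\epsilon+d|\nabla V_\epsilon|\le C/(d+\epsilon).
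\]
The field $F_\epsilon=-\chi_Dd^2\nabla V_\epsilon$ satisfies $|F_\epsilon|\le C\min\{1,d/\epsilon\}$. Test the equation with $\eta_t\varphi$, where $\varphi\in C_c^\infty(\R^n)$, and use \eqref{cutoff}. This shows that $\dv F_\epsilon=f_\epsilon$ in $\R^n$.

Along a sequence $\epsilon\to0$, $V_\epsilon$ converges in $C^1_{\rm loc}(D)$ to a function $v$ with $0\le v\le C/d$ and $|F|\le C$. Dominated convergence gives $\dv F=\mu$. Since $\dv(d^2\nabla v)=0$ in $D$, Harnack's inequality and the gradient estimate give
\begin{equation}\label{loglip}
|\nabla v|\le Cv/d .
\end{equation}

\emph{Step 4: a lower bound at one point of each boundary ball.} Let $B=B_r(\xi)$ be a ball as in (E). Test $\dv F=\mu$ with a cutoff supported in $B$ and equal to $1$ on $B_{r/2}(\xi)$. By (E), (M) and \eqref{loglip}, for every $\delta>0$,
\[
cr^n\le\int_B|F|\le C\delta r^n+Cr^n\sup_{y\in B,\ d(y)\ge\delta r}d(y)v(y).
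\]
Hence, for some $\delta=\delta(n,K)>0$,
\begin{equation}\label{onepoint}
\text{there is }y\in B_r(\xi)\text{ with }d(y)\ge\delta r\text{ and }d(y)v(y)\ge\delta .
\end{equation}

\emph{Step 5: the lower bound everywhere.} The set $D$ need not have Harnack chains, so we argue by compactness. Suppose that no lower bound depending only on $n$ and $K$ holds. After translating and rescaling, we find sets $D_k$, with distance functions $d_k$ and potentials $v_k$, such that $d_k(0)=1$ and $v_k(0)\to0$. They satisfy (M), \eqref{loglip} and $v_k\le C/d_k$ uniformly. Also, \eqref{onepoint} and the exterior ball condition in (E) hold for all balls contained in $B_4$ and centered on $\partial D_k$.

Along a subsequence, $d_k\to d_\infty$ locally uniformly in $\R^n$, and $v_k\to v_\infty$ locally uniformly in $D_\infty=\{d_\infty>0\}$. Split $\R^n$ into three sets:
\[
N=\{x\in D_\infty:v_\infty=0\},\qquad P=\{x\in D_\infty:v_\infty>0\},\qquad Z=\{d_\infty=0\}.
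\]
By \eqref{loglip}, $N$ and $P$ are unions of components of $D_\infty$, and $B_1\subset N$. By Fatou's lemma, $d_\infty$ satisfies the volume bound in (M). The Lipschitz functions $\chi_N\min\{1,d_\infty/\epsilon\}$ are therefore bounded in $W^{1,1}_{\rm loc}$ as $\epsilon\to0$. So $N$ has locally finite perimeter. The same holds for $P$, and hence for $Z$.

Every $\xi\in\partial D_\infty\cap B_3$ is a limit of points $\xi_k\in\partial D_k$. Pass to the limit in the exterior ball condition and in \eqref{onepoint}. For $r<1/2$, we find that $B_{2r}(\xi)$ contains a ball of radius $r/K$ in $Z$ and a ball of radius $\delta r$ in $P$. Thus both $Z$ and $P$ have positive lower density at $\xi$.

There is such a point $\xi$ on $\partial B_1$. So $0<|N\cap B_3|<|B_3|$, and consequently $\Hn(\partial^*N\cap B_3)>0$. Since $\partial^*N\subset\partial D_\infty$, Theorem \ref{federer} shows that at $\Hn$-almost every point of $\partial^*N\cap B_3$, each of $N$, $P$ and $Z$ has density at least $1/2$. This is impossible for three disjoint sets.
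\end{proof}

\section{From solutions to minimizers}\label{sec-min}

With $v$ from Theorem \ref{potential}, define
\[
(u_0,a_0)=(1/v,\ d^2v^2)\ \text{ in }D\cap\cO,\qquad (u_0,a_0)=(0,1)\ \text{ in }\cO\setminus D .
\]
Then $u_0\approx d$, $a_0\approx1$ and $a_0\nabla u_0=F$. So $u_0$ has the required positivity set and flux. In this section we deform it into a minimizer.

The functional $\phi\mapsto\int\phi\,d\mu$ extends by continuity to $H^1_c(\R^n)$ as $\langle\mu,\phi\rangle=-\int F\cdot\nabla\phi$. Put $S(\phi)=\{\phi\ne0\}\setminus D$. We say that a pair $(A,u)$ \emph{has constants $(\alpha,\beta)$} in an open set $U$ if, for all $\phi\in H^1_c(U)$,
\begin{align}
\langle\mu,\phi\rangle^2&\le\alpha\,|S(\phi)|\,\E_A(\phi),\label{T}\\
\int_{D\cap U}\frac{\phi^2}{u^2}&\le\beta\,\E_A(\phi)\qquad\text{if }|S(\phi)|=0 .\label{H}
\end{align}
This definition does not require $u$ to solve an equation.

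\begin{lemma}\label{criterion}
Let $A$ be uniformly elliptic in $U$. Let $0\le u\in H^1_{\rm loc}(U)$ satisfy $\{u>0\}=D\cap U$ and $\dv(A\nabla u)=\mu$ in $U$. If $(A,u)$ has constants $(1,1/4)$ in $U$, then in every ball $B\Subset U$, $u$ is the unique minimizer with its boundary values.
\end{lemma}

\begin{proof}
Let $\phi\in H^1_0(B)$. If $u+\phi$ has a nontrivial negative part, removing it strictly lowers $\F$. So assume $u+\phi\ge0$. Then $|S(\phi^-)|=0$, and $\langle\mu,\phi^-\rangle=0$ by \eqref{T}. Therefore
\[
\F(u+\phi,B)-\F(u,B)=\tfrac12\E_A(\phi)-\langle\mu,\phi^+\rangle+|S(\phi^+)|-|D\cap B\cap\{\phi^-=u\}| .
\]
By \eqref{T}, $\langle\mu,\phi^+\rangle\le|S(\phi^+)|+\frac14\E_A(\phi^+)$. By \eqref{H}, the last set has measure at most $\frac14\E_A(\phi^-)$. So the difference is at least $\frac14\E_A(\phi)$.
\end{proof}

The next lemma uses a pointwise Hardy inequality, in the spirit of \cite{Ha}.

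\begin{lemma}\label{ineq}
The pair $(a_0I,u_0)$ has constants $(C_0,C_0)$ in $\cO$, where $C_0=C_0(n,K)$.
\end{lemma}

\begin{proof}
Let $\phi\in H^1_c(\cO)$ and $S=S(\phi)$. Let $\mathcal M$ be the uncentered Hardy--Littlewood maximal operator, and put
\[
g=\mathcal M|\nabla\phi|,\qquad \kappa=\tfrac12(2K)^{-n},\qquad G=\{\mathcal M\chi_S>\kappa\},\qquad \rho=\dist(\cdot,\R^n\setminus G).
\]
Then $G$ is open, $|G|\le C|S|$ and $\|g\|_2\le C\|\nabla\phi\|_2$.

Let $x\in D\cap\cO$ satisfy $\rho(x)\le d(x)$. The ball $B=B_{2d(x)}(x)$ contains a point outside $G$, so $|S\cap B|\le\kappa|B|$. By (E), $|B\setminus D|\ge2\kappa|B|$. Hence $\phi$ vanishes on a subset of $B$ of measure at least $\kappa|B|$. By \cite[Lemma 7.16]{GT}, for almost every such $x$,
\begin{equation}\label{pointwise}
|\phi(x)|\le C\int_B\frac{|\nabla\phi(y)|}{|x-y|^{n-1}}\,dy\le Cd(x)g(x).
\end{equation}
If $|S|=0$, then $\rho\equiv0$. In that case \eqref{pointwise} and $u_0\approx d$ give \eqref{H}.

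In general, let $\zeta=\min\{1,\rho/d\}$ in $D$. We have $|\nabla\zeta|\le2/d$ on $\{0<\rho<d\}$, and $\nabla\zeta=0$ almost everywhere else. So \eqref{pointwise} implies
\[
|(1-\zeta)\phi|\le Cdg,\qquad|\nabla(\zeta\phi)|\le Cg\chi_G\quad\text{in }D .
\]
Test $\dv F=0$ in $D$ with $\eta_t(1-\zeta)\phi$. By \eqref{cutoff}, $\int_DF\cdot\nabla((1-\zeta)\phi)=0$. Thus
\[
|\langle\mu,\phi\rangle|=\Big|\int_DF\cdot\nabla(\zeta\phi)\Big|\le C\int_Gg\le C|S|^{1/2}\|\nabla\phi\|_2,
\]
which is \eqref{T}.
\end{proof}

Replacing $(A,u)$ by $(LA,u/L)$ changes the constants $(\alpha,\beta)$ to $(\alpha/L,L\beta)$, so it does not improve their product. To make both small, we compress $D$ by a flow, in the manner of Moser \cite{Mo}.

Fix $L=128C_0$, and then $T=T(n,K)>0$ with $Le^{-T}C_0\le1/128$. Let $\Phi$ be the time-$T$ flow of $-X$, where $X$ is the field of Lemma \ref{field}. It is a bi-Lipschitz map of $\R^n$, with constant $e^{CT}$, and it fixes every point outside $D$. In particular $\Phi(D)=D$ and $d\circ\Phi\approx d$. In $D$ it is smooth, and Liouville's formula gives
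\[
c\le J:=\det\nabla\Phi\le e^{-T}.
\]
Put $U=\Phi(\cO)$. Define $v_1$ and $W_1$ in $D$ by
\[
v_1\circ\Phi=Lv,\qquad W_1\circ\Phi=\frac{d^2}{LJ}\,\nabla\Phi\,(\nabla\Phi)^{\mathsf T},
\]
and set
\[
(u_1,A_1)=(1/v_1,\ v_1^2W_1)\ \text{ in }D\cap U,\qquad (u_1,A_1)=(0,LI)\ \text{ in }U\setminus D .
\]

\begin{lemma}\label{flow}
We have $W_1\approx d^2I$ and $0\le v_1\le C/d$ in $D$, and $u_1\approx d$ and $A_1\approx I$ in $U$. The field $F_1=-\chi_DW_1\nabla v_1$ satisfies $\dv F_1=\mu$ in $\R^n$. The pair $(A_1,u_1)$ has constants $(1/128,1/128)$ in $U$.
\end{lemma}

\begin{proof}
The bounds follow from Theorem \ref{potential} and the bi-Lipschitz bound for $\Phi$. Since $\Phi$ fixes the complement of $D$, we have $S(\phi\circ\Phi)=S(\phi)$. For the same reason $\langle\mu,\phi\circ\Phi\rangle=\langle\mu,\phi\rangle$, first for Lipschitz $\phi$ and then by density. A change of variables gives $\int F_1\cdot\nabla\phi=\int F\cdot\nabla(\phi\circ\Phi)$, so $\dv F_1=\mu$. For $\phi\in H^1_c(U)$, it also gives
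\[
\E_{A_1}(\phi)=L\,\E_{a_0I}(\phi\circ\Phi),\qquad
\int_{D\cap U}\frac{\phi^2}{u_1^2}\le L^2e^{-T}\int_{D\cap\cO}\frac{(\phi\circ\Phi)^2}{u_0^2}.
\]
By Lemma \ref{ineq}, the new constants are $(C_0/L,\,Le^{-T}C_0)$.
\end{proof}

Since $A_1\nabla u_1=F_1$ in $U$, Lemma \ref{criterion} already shows that $u_1$ is a minimizer for the anisotropic medium $A_1$.

\section{Isotropic media}\label{sec-iso}

In this section we replace $A_1$ by a scalar coefficient without changing $D$ or $\mu$, and then finish the proof of Theorem \ref{converse}.

\begin{theorem}\label{iso}
Assume (J), (M) and (E), and let $U=\Phi(\cO)$. There are a measurable scalar $a\approx1$ and a continuous $u\in H^1_{\rm loc}(U)$ such that $u\approx d$, $\dv(a\nabla u)=\mu$ in $U$, and $(aI,u)$ has constants $(1,1/4)$ in $U$.
\end{theorem}

\begin{proof}
Cover $D\cap U$, up to a null set, by disjoint open cubes $Q_1,Q_2,\dots$ with $2Q_j\Subset D\cap U$. We obtain $A_{j+1}$ from $A_j$ by replacing it on $Q_j$ with a scalar matrix. Put $W_j=u_1^2A_j$ in $D\cap U$ and $W_j=W_1$ in $D\setminus U$. We also construct continuous functions $0\le v_j\in H^1_{\rm loc}(D)$ so that:
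\begin{enumerate}
\item[(1)] $(A_j,u_1)$ has constants $(\alpha_j,\beta_j)$ in $U$, both strictly less than $1/64$;
\item[(2)] $F_j=-\chi_DW_j\nabla v_j$ belongs to $L^2_{\rm loc}(\R^n)$, and $\dv F_j=\mu$;
\item[(3)] $|v_{j+1}-v_j|\le2^{-j-2}v_j$ in $D$.
\end{enumerate}
Lemma \ref{flow} gives (1) and (2) for $j=1$. Suppose that $A_j$ and $v_j$ have been chosen, and write $Q=Q_j$. On $Q$ we still have $A_j=A_1$. By Theorem \ref{Gconv}, there are scalars $b_k\approx1$, with bounds independent of $j$, such that $b_kI$ $G$-converges to $A_j$ on $Q$. Let $A^k$ and $W^k$ be obtained from $A_j$ and $W_j$ by putting $b_kI$ and $u_1^2b_kI$, respectively, on $Q$. We show that $A_{j+1}=A^k$ works for large $k$.

\emph{Step 1: the inequalities.} Let $\epsilon>0$. We claim that for all large $k$, each $\phi\in H^1(2Q)$ has a modification $\phi'\in\phi+H^1_0(2Q)$ with
\begin{equation}\label{modify}
\E_{A_j}(\phi';2Q)\le(1+\epsilon)\E_{A^k}(\phi;2Q),\qquad\|\phi'-\phi\|_2^2\le\epsilon\,\E_{A^k}(\phi;2Q).
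\end{equation}
Otherwise, along a subsequence, there are counterexamples $\phi_k$ with mean zero, $\E_{A^k}(\phi_k;2Q)=1$ and $\phi_k\rightharpoonup\phi$ in $H^1(2Q)$. Take $\zeta\in C_c^\infty(2Q)$ with $0\le\zeta\le1$ and $\zeta=1$ on $Q$. Put $\psi_k=\phi_k-\phi$ and $\phi_k'=\phi+(1-\zeta)\psi_k$. By Rellich's theorem, $\|\phi_k'-\phi_k\|_2\to0$.

On $Q$ we have $\phi_k'=\phi$, and Theorem \ref{Gconv}(iii) gives $\E_{A_j}(\phi;Q)\le\E_{A^k}(\phi_k;Q)+o(1)$. On $2Q\setminus Q$ the two coefficients agree. If $\E$ denotes the energy there, then
\[
\E(\phi_k')=\E(\phi)+\E((1-\zeta)\psi_k)+o(1)\le\E(\phi)+\E(\psi_k)+o(1)=\E(\phi_k)+o(1).
\]
So $\phi_k'$ satisfies \eqref{modify} for large $k$, a contradiction.

The modification changes neither $S(\phi)$ nor $\langle\mu,\phi\rangle$, and $u_1$ is bounded below on $2Q$. Apply \eqref{T} and \eqref{H} for $A_j$ to $\phi'$, with $\epsilon$ small. This gives (1) for $A^k$, for all large $k$.

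\emph{Step 2: the potential.} Let $\mathcal V$ be the completion of $C_c^\infty(D)$ in the norm $\|d\nabla w\|_2$. By \eqref{HS}, $\mathcal V\subset L^2(D)\cap H^1_{\rm loc}(D)$. The Lax--Milgram theorem gives a bounded sequence $w_k\in\mathcal V$ with
\[
\dv(W^k\nabla w_k)=\dv\big((W_j-W^k)\nabla v_j\big),
\quad\text{that is,}\quad\dv\big(W^k\nabla(v_j+w_k)\big)=0\ \text{ in }D .
\]
By Theorem \ref{Gconv}, every weak limit $w\in\mathcal V$ solves $\dv(W_j\nabla w)=0$, so $w=0$. By the interior H\"older estimate, $w_k\to0$ locally uniformly in $D$. Fix $k$ so large that Step 1 applies and $|w_k|<2^{-j-2}v_j$ on $2Q$.

For either sign, $z=(\pm w_k-2^{-j-2}v_j)^+$ vanishes on $2Q$ and is a subsolution for $W_j$ in $D$. It belongs to $L^2(D)$, since $z\le|w_k|$. Caccioppoli's inequality gives
\[
\int\eta^2d^2|\nabla z|^2\le C\int z^2d^2|\nabla\eta|^2
\]
for Lipschitz $\eta$ with compact support in $D$. Take $\eta(x)=\eta_t(x)\theta(tx)$, with $\theta$ as in the proof of Lemma \ref{field}. As $t\to0$, $d|\nabla\eta|$ stays bounded and tends to zero pointwise. Hence $\nabla z=0$. By (J), every component of $D$ has infinite measure, so $z=0$. Thus $v_{j+1}=v_j+w_k$ satisfies (3).

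The field $F_{j+1}-F_j$ is divergence free in $D$, and $|F_{j+1}-F_j|/d\in L^2(D)$. By \eqref{cutoff}, it is divergence free in $\R^n$. This gives (2) and completes the induction.

\emph{Step 3: the limit.} The matrices $A_j$ and $W_j$ converge almost everywhere to limits $A_\infty\approx I$ and $W_\infty\approx d^2I$, and $A_\infty$ is scalar. By dominated convergence, $(A_\infty,u_1)$ has constants $(1/64,1/64)$. By (3), $v_j\to v_\infty$ locally uniformly in $D$, and
\[
v_1/2\le v_j\le2v_1\qquad(1\le j\le\infty).
\]
Caccioppoli's inequality gives $\int_B|F_j|^2\le C|B|$ for each ball $B=B_{d(x)/4}(x)$, $x\in D$. Summing over a Whitney cover, we see that $F_j$ is bounded in $L^2_{\rm loc}(\R^n)$. Therefore $F_j$ converges weakly to $F_\infty=-\chi_DW_\infty\nabla v_\infty$, and $\dv F_\infty=\mu$.

Define $u=1/v_\infty$ and $aI=v_\infty^2W_\infty=(v_\infty/v_1)^2A_\infty$ in $D\cap U$. In $U\setminus D$, put $u=0$ and $a=L$. Then $a\approx1$, $u\approx d$, and $a\nabla u=F_\infty$ in $D\cap U$. The function $u$ is continuous, and approximation by $(u-t)^+$ shows that $u\in H^1_{\rm loc}(U)$. Hence $\dv(a\nabla u)=\mu$ in $U$. Finally, $aI\ge A_\infty/4$ and $u\ge u_1/2$, so $(aI,u)$ has constants $(4/64,16/64)$.
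\end{proof}

\begin{proof}[Proof of Theorem \ref{converse}]
By Theorem \ref{iso} and Lemma \ref{criterion}, it suffices to arrange (J), (M) and (E), with a new constant depending only on $n$ and $K$.

Suppose first that $\Omega=\R^n$. Take $\cO=\R^n$ and $\mu=q\Hn|_\Gamma$. Condition (J) follows from (c) by letting $r\to\infty$ and using the Arzel\`a--Ascoli theorem. By (a), for $\epsilon\le r$ the set $\Gamma\cap B_{2r}(x)$ can be covered by $C(r/\epsilon)^{n-1}$ balls of radius $\epsilon$. This gives the volume bound in (M), which is trivial for $\epsilon>r$. The bounds for $\mu$ follow from (a), and the exterior balls from (b). Here $U=\Phi(\R^n)=\R^n$.

In the general case, translate and dilate so that $\xi_0=0$ and $B_{10K^2}\subset\Omega$. Both admissibility and the conclusion are invariant under these operations, with $u$ rescaled as $u(rx)/r$. Put
\[
D'=D\cup(\R^n\setminus\overline B_1),\qquad\mu=q\,\Hn|_{\Gamma\cap\overline B_1},\qquad\cO=B_{1/5},
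\]
and let $d'\ge d$ be the distance function of $D'$.

If $|x|>1$, the outward radial ray satisfies (J). If $x\in D\cap\overline B_1$, follow the curve in (c) with $r=4K$. Its endpoint $y$ satisfies $|y|\ge d(y)\ge4$, because $0\notin D$. Continue radially from $y$. At time $4K+t$ we have $d'\ge3+t\ge(4K+t)/(2K)$. This proves (J).

Since $\partial D'\subset(\Gamma\cap\overline B_1)\cup\partial B_1$, the covering argument above proves (M). If $x\in D'\cap\cO$, then $d'(x)\le|x|$, so $B_{4d'(x)}(x)\subset B_1$. In $B_1$ the sets $D'$ and $D$ agree, and (E) follows from (a) and (b).

The resulting set $\Phi(\cO)$ is a neighborhood of $\Phi(0)=0$. We take for $U$ its intersection with $B_1$.
\end{proof}

\end{document}
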